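\documentclass[11pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fS}{{\mathfrak S}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\be}{{\bf e}}
\newcommand{\hv}{h^{\vee}}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\im}{{\rm Im}\,}
\newcommand{\ev}{{\rm ev}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bs}{\backslash}
\newcommand{\pf}{\noindent{\it Proof.} }
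\newcommand{\epf}{\hfill $\Box$ \medskip}

\begin{document}

\title{\bf On the Completeness of Eisenstein Series for Loop Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The Siegel-Weil theorem of Garland and Zhu \cite{gz1,gz2} says that a certain automorphic function on a loop group, built from theta series, is an Eisenstein series. For a reductive group one knows how far the Eisenstein series are from exhausting the automorphic forms: by the theorems of Langlands \cite{Lan} and Franke \cite{Fr}, only the cusp forms are missing. In this paper we prove a theorem of this kind for loop groups. In the range where the Eisenstein series converge, nothing is missing: every Hecke-finite automorphic form is a finite sum of Eisenstein series (Theorem \ref{main}). We also find the level at which cusp forms cease to exist (Theorems \ref{vanish} and \ref{exist}).

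Here is a short account of the results. Let $G$ be the real loop group of a simple Chevalley group of rank $\ell$, with its central extension and its loop rotations. Let $\Gamma$ be the group of integer points and $K$ the ``maximal compact'' subgroup. Let $X\subset G/K$ be the part on which the rotation parameter $e^r$ exceeds $1$; this is where theta series and Eisenstein series converge. A function has level $s$ if the center $\R^*$ acts on it by $|\cdot|^s$. By an automorphic form we mean a continuous function on $\Gamma\bs X$, of some level, which has moderate growth and is an eigenfunction of the Casimir operator (Definition \ref{defaut}). Let $\hv$ be the dual Coxeter number. We prove that, for each Casimir eigenvalue,
\[ \dim\{\mbox{cusp forms of level } s\}=\begin{cases}0&\mbox{if }\re s>\hv,\\ \infty&\mbox{if }\re s<\hv.\end{cases} \]
The levels allowed by Godement's criterion are those with $\re s>2\hv$. For these levels the spherical Hecke operators of Braverman and Kazhdan \cite{BK1} act on automorphic forms. Our main result is that, if $\re s>2\hv$ and $f$ is Hecke-finite at one prime $p>2\ell+1$, then
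\[ f(x)=\sum_{j=1}^N\ \sum_{\gamma\in(\Gamma\cap P_j)\bs\Gamma}\varphi_j(\gamma x). \]
Here the $P_j$ are proper parabolic subgroups, the $\varphi_j$ are classical automorphic forms on their finite dimensional Levi subgroups, and the series converge absolutely. We also prove that the Hecke eigenspaces are finite dimensional, which is the loop version of Harish-Chandra's theorem \cite{HC}. Finally, the Satake parameters of any eigenform are those of a cusp form on a finite dimensional Levi subgroup.

Earlier work has dealt with particular families of forms. The Eisenstein series were introduced and shown to converge by Garland \cite{G2,G3}; see \cite{Liu,GMP,CGLLM} for later developments. Chen and Zhu \cite{CZ} identified further theta lifts with Eisenstein series. Braverman and Kazhdan (\cite{BK2}, \S6) asked whether non-zero cusp forms exist. Liu and Zhu \cite{LZ} constructed the first cuspidal functions, on the loop group of $SL_2$. They state the Casimir and Hecke properties of these functions as expectations, and describe a spectral theory as out of reach. We know of no earlier theorem that describes all the automorphic forms of a given level on a loop group.

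We work with $K$-invariant forms for the full group $\Gamma$ over $\Q$, as in \cite{G2,G3,GMP}. The theta integrals of \cite{gz2,LZ} live on a metaplectic cover and may be ramified, so our theorems do not formally contain the results of those papers. We do not treat the line $\re s=\hv$, nor completeness for $\re s\le2\hv$.

Two supports of the classical theory are absent. First, the Casimir operator is not elliptic. It is a heat operator with time $r$, as is familiar from the theory of affine characters and spherical functions \cite{EFK}. The direction of time depends on the sign of $\re s-\hv$, and this produces the dichotomy above. Second, the Hecke algebra of a Levi subgroup is not finite over that of $G$, so a constant term need not be a classical automorphic form. We divide by the Satake transforms, which are theta functions, using a theorem of Skoda \cite{Sk}. This shows that a loop rotation acts on the constant terms through a compact operator, whose spectral decomposition gives an asymptotic expansion in classical automorphic forms. We then remove the leading terms one after another, in the spirit of Franke's filtration. The heat equation forces this process to stop.

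The sections are arranged as follows. In \S2 we set up the groups and define automorphic forms. In \S3 we prove the vanishing theorem, and in \S4 we construct cusp forms. Hecke operators are discussed in \S5 and the asymptotic expansion in \S6. The main theorem is proved in \S7. One lemma from \S6, which concerns only finite dimensional groups, is proved in \S8.

\section{Loop Groups and Automorphic Forms}

In this section we fix notation (Section 2.1), collect the estimates we need on Siegel sets (Section 2.2), and define automorphic forms (Section 2.3).

\medskip

\noindent{\bf 2.1. The groups.} Let $G_0$ be a simple, simply connected Chevalley group of rank $\ell$, with coroot lattice $Q^\vee$ and Weyl group $W_0$. Let $\mathfrak g$ be the associated untwisted affine Lie algebra over $\R$ \cite{Kac}. It has simple roots $\alpha_i$ and reflections $w_i$ for $i\in I=\{0,\dots,\ell\}$, Weyl group $W=W_0\ltimes Q^\vee$, imaginary root $\delta=\sum n_i\alpha_i$, central element $c$ and degree operator $d$. Put $Y=Q^\vee\oplus\Z c\oplus\Z d$ and $\fa=Y\otimes\R$. We write the elements of $\fa$ and the invariant form as
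\[ H=y+zc+rd,\qquad (H,H)=|y|^2+2zr,\qquad y\in Q^\vee\otimes\R. \]
The fundamental weights $\Lambda_i$ vanish on $d$, and $\rho=\sum\Lambda_i$. Thus $\delta(H)=r$, $\Lambda_0(H)=z$ and $\rho(c)=\hv$.

For a field $F$ of characteristic $0$, let $G(F)$ be the standard central extension of $G_0(F((t)))$ by $F^*$, extended by the loop rotations. Its torus $\bf T$ has cocharacter lattice $Y$. For a subring $R\subset F$, let $U(R)$ be the group of elements of $G_0(R[[t]])$ that are upper unipotent modulo $t$, and let $B={\bf T}U$. When no ring is indicated we mean real points. Let $U^n\subset U$ be the closed subgroup corresponding to the roots of height at least $n$. It is normal in $B$, and $U=\varprojlim U/U^n$.

The letter $J$ always denotes a proper subset of $I$, and $(i)=I-\{i\}$. The parabolic subgroup $P_J=M_JU_J$ has a finite dimensional split reductive Levi factor $M_J$, with simple roots $\alpha_j$ $(j\in J)$ and simply connected derived group. Let $W_J$ be its Weyl group and $\rho_J$ the half sum of its positive roots. Let $\fa_J\subset\fa$ be the common kernel of these roots.

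Let $\Gamma$ be generated by $B(\Z)$ and the groups $SL_2(\Z)$ attached to the simple roots. Define $K_p\subset G(\Q_p)$ in the same way, with $\Z_p$ in place of $\Z$. Let $K$ be generated by ${\bf T}(\Z)$ and the groups $SO_2$ attached to the simple roots. We use the following standard facts (\cite{G1}; see also \cite{GMP}). One has the Bruhat decomposition, and
\begin{equation}\label{rational}
G(\Q)=\Gamma B(\Q),\qquad \Gamma_J:=\Gamma\cap P_J=M_J(\Z)U_J(\Z),
\end{equation}
and likewise for $K_p$. The integrable module of highest weight $\Lambda_i$ has a $K$-invariant inner product with orthogonal weight spaces. It contains a $\Gamma$-stable lattice, which is the sum of its weight components and on which the inner product is integral. The lattice contains a highest weight vector $v_i$ of norm $1$. Each $x\in G/K$ is uniquely of the form $x=ue^{H(x)}K$ with $u\in U$ and $H(x)\in\fa$.

We give $G/K=U\times\fa$ the product topology, and regard $H,y,z,r$ as functions on it. The function $r$ is $\Gamma$-invariant, and we put $X=\{r>0\}$. A function has {\it level} $s\in\C$ if $f(e^{zc}x)=e^{sz}f(x)$. We always write
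\[ \sigma=\re s,\qquad k=s-\hv. \]
If $U'$ is $U_J$ or $U^n$, then $U'(\Z)\bs U'$ is a projective limit of compact nilmanifolds and has a unique invariant probability measure. For a left $U(\Z)$-invariant function $f$ we set
\[ f_J(x)=\int_{U_J(\Z)\bs U_J}f(ux)\,du,\qquad f^{[n]}(x)=\int_{U^n(\Z)\bs U^n}f(ux)\,du. \]

\noindent{\bf 2.2. Siegel sets and Eisenstein series.} For $a\ge0$ put
\[ \cC_a=\{H\in\fa\mid r>0,\ \alpha_i(H)\ge-a\mbox{ for all }i\},\qquad \fS_a=\{x\mid H(x)\in\cC_a\}. \]
We write $f\ll g$ if for each $r_0>0$ there is a constant $C$ such that $|f|\le Cg$ when $r\ge r_0$. For example, $|y|\ll r$ on $\fS_a$.

\begin{lemma}\label{red}
(1) Uniformly for $x\in\fS_a$ and $\gamma\in\Gamma$, we have $e^{\Lambda_i(H(\gamma x))}\ll e^{\Lambda_i(H(x))}$. If $\gamma\notin\Gamma_{(i)}$, then $e^{\Lambda_i(H(\gamma x))}\ll e^{(\Lambda_i-\alpha_i)(H(x))}$.
\newline (2) For all $x\in X$ and $\gamma\in\Gamma$, we have $z(\gamma x)\le z(x)+|y(x)|^2/2r$.
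\newline (3) $X=\Gamma\fS_1$.
\end{lemma}

\pf Let $x=ue^HK$. Applying $(\gamma ue^H)^{-1}$ to $v_i$ gives
\begin{equation}\label{norm}
e^{-\Lambda_i(H(\gamma x))}=\|e^{-H}u^{-1}\gamma^{-1}v_i\|.
\end{equation}
Let $\mu$ be minimal among the weights occurring in $\gamma^{-1}v_i$. The $\mu$-component has norm at least $1$ and is not changed by $u^{-1}$. Hence $\Lambda_i(H(\gamma x))\le\mu(H)$. If $\gamma\notin\Gamma_{(i)}$, then $\mu\ne\Lambda_i$, so $\mu\le\Lambda_i-\alpha_i$. From $(\mu,\mu)\le(\Lambda_i,\Lambda_i)$ (\cite{Kac}, Proposition 11.4) we get, by completing the square,
\begin{equation}\label{square}
\mu(H)\le\Lambda_i(c)\Big(z+\frac{|y|^2}{2r}\Big)+\frac{r(\Lambda_i,\Lambda_i)}{2\Lambda_i(c)}.
\end{equation}
For $i=0$ this is (2). Now let $H\in\cC_a$ and $r\ge r_0$. Shrinking the numbers $\alpha_j(H)+a$ by a common factor, we can write
\begin{equation}\label{split}
H=H_0+H_1,\qquad \alpha_j(H_1)\ge0\mbox{ for all }j,
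\end{equation}
with $H_0$ in a fixed compact subset of $\{r=r_0\}$. By (\ref{square}), $(\mu-\Lambda_i)(H)\le C+(\mu-\Lambda_i)(H_1)$, which gives (1).

If $\alpha_i(H(x))<-1$, an element of the $i$-th $SL_2(\Z)$ replaces $H(x)$ by $H'=H(x)+b\alpha_i^\vee$ with $\alpha_i(H')\ge\log(\sqrt3/2)>-1/3$. This increases $\rho(H)$ by $b\ge1/3$. By (\ref{square}), $\rho(H)$ is bounded above on $\Gamma x$, so the process stops. This proves (3). \epf

We call $\xi\in\fa^*$ a {\it Godement weight} if $\xi(\alpha_i^\vee)>2$ for all $i$.

\begin{theorem}[Garland \cite{G3}]\label{garland}
Let $\xi$ be a Godement weight and $r_0>0$. The series
\[ E_\xi(x)=\sum_{\gamma\in\Gamma_\emptyset\bs\Gamma}e^{\xi(H(\gamma x))} \]
converges uniformly for $x=ue^HK$, where $H$ lies in a compact subset of $\{r=r_0\}$ and $u$ lies in a compact set that maps onto $U(\Z)\bs U$.
\end{theorem}

By (\ref{norm}), each term of $e^{-\xi(H)}E_\xi(ue^H)$ can only decrease when we add to $H$ an element $H_1$ as in (\ref{split}). So $E_\xi$ is continuous on $X$, the series converges uniformly on compact sets, and
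\begin{equation}\label{Ebound}
e^{\xi(H)}\le E_\xi\ll e^{\xi(H)}\quad\mbox{on }\fS_a.
\end{equation}
Suppose that $b>0$ and that $\xi-b\Lambda_j$ is a Godement weight for each $j\notin J$. Since $\Gamma_J=\bigcap_{j\notin J}\Gamma_{(j)}$, Lemma \ref{red}(1) and (\ref{Ebound}) for $\xi-b\Lambda_j$ give
\begin{equation}\label{Etail}
\sum_{\gamma\in\Gamma_\emptyset\bs(\Gamma-\Gamma_J)}e^{\xi(H(\gamma x))}\ll\sum_{j\notin J}e^{(\xi-b\alpha_j)(H(x))}\quad\mbox{on }\fS_a.
\end{equation}
For a left $\Gamma_J$-invariant function $\varphi$ we write $E_J(\varphi)(x)=\sum_{\gamma\in\Gamma_J\bs\Gamma}\varphi(\gamma x)$.

\medskip

\noindent{\bf 2.3. Automorphic forms.} The invariant form and the Chevalley involution define an inner product on each root space $\mathfrak g_\alpha$. Let ${\mathcal Z}_\alpha$ be an orthonormal basis. For $\alpha>0$ we view its elements as left invariant vector fields on $U$. In the coordinates $(u,H)$ the Casimir operator is
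\begin{equation}\label{casimir}
\Omega=e^{\rho(H)}\Big(2\partial_z\partial_r+\Delta_y+2\sum_{\alpha>0}\sum_{Z\in{\mathcal Z}_\alpha}e^{2\alpha(H)}Z^2\Big)e^{-\rho(H)}.
\end{equation}
On left $U^n$-invariant functions the sum is finite. A {\it $\nu$-solution} is a continuous function $\Phi$ which is left invariant under some $U^n$ and satisfies $\Omega\Phi=\nu\Phi$ as a distribution on the finite dimensional quotient by $U^n$.

Left translates of $\nu$-solutions by elements of $G$ are $\nu$-solutions. Indeed, write $G/K=P_J/(K\cap M_J)$. Then $\Omega$ is the sum of the Casimir operator of $M_J$, a constant, the central vector field $-2(\rho-\rho_J)$, and $2\sum Z^2$, where $Z$ runs through our basis of the Lie algebra of $U_J$ and acts as a left invariant field on $P_J$. Each of these commutes with $K\cap M_J$. So $\Omega$ commutes with the groups $P_J$, and they generate $G$.

\begin{defn}\label{defaut}
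Let $s,\nu\in\C$. The space $\cA(s,\nu)$ of automorphic forms consists of the continuous functions $f$ of level $s$ on $\Gamma\bs X$ such that
\newline (1) $f^{[n]}$ is a $\nu$-solution for every $n$;
\newline (2) for some $C$ and $N$, $|f|\le Ce^{\sigma z+Nr}$ on $\fS_1\cap\{r\ge1\}$.
\newline We call $f$ a cusp form if $f_J=0$ for every proper subset $J$ of $I$.
\end{defn}

Condition (1) is a weak form of the equation $\Omega f=\nu f$; it asks for no bounds on derivatives. By compactness, (2) is equivalent to $f\ll e^{\sigma z+Nr}$ on $\fS_1$.

\begin{lemma}\label{sum}
Let $\Phi$ be a $\nu$-solution of level $s$, left invariant under a group $\Gamma'$ with $U(\Z)\subset\Gamma'\subset\Gamma$. Suppose that $\sum_{\Gamma'\bs\Gamma}|\Phi(\gamma x)|$ converges uniformly on compact sets and satisfies (2). Then $\sum_{\Gamma'\bs\Gamma}\Phi(\gamma x)$ lies in $\cA(s,\nu)$.
\end{lemma}

\pf The terms from one double coset $\Gamma'\gamma U(\Z)$ are $\nu$-solutions invariant under a common $U^m$. So their sum is a $U(\Z)$-invariant $\nu$-solution, and so is its average over $U^n$. Now sum over the double cosets. \epf

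\section{A Vanishing Theorem}

In this section we show that, when $\sigma>\hv$, an automorphic form whose constant terms decay fast enough is zero. We first compare integrals over two Siegel sets.

\begin{lemma}\label{compare}
Let $F\ge0$ be a $\Gamma$-invariant Borel function of level $2\hv$ on $X$. Put $\Psi(H)=e^{-2\rho(H)}F_\emptyset(e^H)$, which is a function of $(y,r)$. Then
\[ \int_{y+rd\in\cC_2}\Psi\,dy\ \ll\ \int_{y+rd\in\cC_1}\Psi\,dy, \]
with constants independent of $F$.
\end{lemma}

\pf Fix $r\ge r_0$. Let $D_0=\{H\in\cC_2\mid\delta(H)=r,\ 0\le\rho(H)\le1\}$, and let $D$ be the closed convex hull of $WD_0$. By Lemma \ref{red}(1), $\rho\le C$ on $D$, where $C$ depends only on $r_0$. For $b\ge0$ put
\[ D(b)=\{H\in D\mid\rho(H)\ge b\},\qquad {\mathcal J}(b)=\int_{D(b)}\Psi\,dy\,dz. \]
On $D(0)$ we have $\alpha_i(H)=\rho(H)-\rho(w_iH)\ge-C$.

Fix $i$ and a line parallel to $\alpha_i^\vee$. The points $x$ with $H(x)$ on this line form, modulo $U_{\{i\}}$, an upper half plane with imaginary part $e^{\alpha_i(H)}$. On it $F_{\{i\}}$ is $SL_2(\Z)$-invariant. Up to a factor depending only on the line, the integral of $\Psi$ over a subset of the line is the hyperbolic integral of $F_{\{i\}}$ over the corresponding part of the strip $|{\rm Re}|\le1/2$.

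A point of the strip with $-C\le\alpha_i(H)<-1$ is carried into the standard fundamental domain by one of a bounded number of elements of $SL_2(\Z)$. This replaces $H$ by $H'$, where $-1/3\le\alpha_i(H')\le-\alpha_i(H)$. So $H'$ lies on the segment $[H,w_iH]$, and $\rho(H')\ge\rho(H)+1/3$. Hence $H\in D(b)$ implies $H'\in D(b+1/3)$. Integrating over the lines and summing over $i$, we find
\[ {\mathcal J}(b)\le\int_{D(0)\cap\cC_1}\Psi\,dy\,dz+C'{\mathcal J}(b+1/3). \]
Since ${\mathcal J}(b)=0$ for $b>C$, a bounded number of iterations bounds the integral over $D_0$ by a multiple of the first term on the right. In both of these integrals $z$ runs over an interval of bounded length, and in the first the length is $1/\hv$. \epf

\begin{theorem}\label{vanish}
Let $\sigma>\hv$. There is a number $N_0=N_0(s,\nu)$ with the following property. If $f\in\cA(s,\nu)$ and $f_{(i)}\ll e^{\sigma z-N_0r}$ on $\fS_2$ for all $i$, then $f=0$. In particular, $\cA(s,\nu)$ contains no non-zero cusp form.
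\end{theorem}

\pf Put $v=e^{-\rho(H)-kz}f$, which is a function of $(u,y,r)$, and put $v_n=v^{[n]}$. By (\ref{casimir}),
\begin{equation}\label{heat}
2k\,\partial_rv_n+\Delta_yv_n+2\sum_{\alpha,Z}e^{2\alpha(H)}Z^2v_n=\nu v_n.
\end{equation}
Since $\re k>0$, this is a parabolic equation with time $-r$. So $v_n$ is smooth.

Let $\|\cdot\|$ be the $L^2$-norm for $du\,dy$ over the part of $U(\Z)\bs\fS_2$ with $r$ fixed. Let $\omega=\prod_i\omega_0(\alpha_i(H))$, where $\omega_0:\R\to[0,1]$ is smooth, is $0$ on $(-\infty,-2]$ and is $1$ on $[-1,\infty)$. Set $\cN(r)=\|\omega v\|^2$. The function $z^*(x)=\sup_\gamma z(\gamma x)$ is $\Gamma$-invariant, and $z^*-z\ll1$ on $\fS_2$ by Lemma \ref{red}. Lemma \ref{compare}, applied to $F=|f|^2e^{-2(\re k)z^*}$, gives
\begin{equation}\label{vN}
\|v_n\|^2\le\|v\|^2\ll\cN(r),
\end{equation}
with constants independent of $f$.

Multiply (\ref{heat}) by $k^{-1}\omega^2\bar v_n$, integrate by parts and take real parts. The derivatives of $\omega$ are bounded, and the term $O(\|\omega\nabla_yv_n\|\,\|v_n\|)$ is absorbed by $\re(1/k)\|\omega\nabla_yv_n\|^2+C\|v_n\|^2$. We obtain
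\begin{equation}\label{energy}
\frac d{dr}\|\omega v_n\|^2\ge2\,\re(1/k)\sum_{\alpha,Z}\|e^{\alpha(H)}\omega Zv_n\|^2-C\|v_n\|^2.
\end{equation}

We next prove a Poincar\'e inequality that is uniform in $n$. For a smooth function $g$ on $U(\Z)U^n\bs U$ we claim that
\begin{equation}\label{poincare}
\int|g|^2du-\int|g_{(i)}|^2du\le C\sum_Z\int|Zg|^2du,
\end{equation}
where $Z$ runs through our basis of the Lie algebra of $U_{(i)}$. Grade this Lie algebra by the coefficient of $\alpha_i$, with pieces $\mathfrak u_m$, $m\ge1$. Let $g_m$ be the average of $g$ over the subgroup of degrees $\ge m$. These averages are orthogonal projections commuting with the fields $Z$. So the left side of (\ref{poincare}) is $\sum_m\int|g_{m+1}-g_m|^2$.

The function $Z\mapsto g_{m+1}(u\exp Z)$ on $\mathfrak u_m$ has mean $g_m(u)$. It is periodic under ${\rm Ad}(u)^{-1}\mathfrak u_m(\Z)$, where $\mathfrak u_m(\Z)$ is spanned by the Chevalley basis. Here $u$ acts through its image in $U\cap M_{(i)}$, which we may take in a fixed compact set. Multiplication by $t$ is an isometry $\mathfrak u_m\to\mathfrak u_{m+n_i}$ that respects these lattices. So the flat tori that occur form a compact family, and
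\[ \int|g_{m+1}-g_m|^2\le C\sum_{Z\in\mathfrak u_m}\int|Zg_{m+1}|^2\le C\sum_{Z\in\mathfrak u_m}\int|Zg|^2 \]
with $C$ independent of $m$. This proves (\ref{poincare}).

For $H\in\cC_2$ choose $i$ with $\alpha_i(H)\ge r/\sum n_j$. Each root $\alpha$ of $U_{(i)}$ is one of finitely many such roots plus a non-negative multiple of $\delta$, so $\alpha(H)\ge\alpha_i(H)-C$. Therefore, given $L>0$, the first term on the right of (\ref{energy}) is at least $L(\|\omega v_n\|^2-\sum_i\|v_{(i)}\|^2)$ when $r\ge r(L)$. As $n\to\infty$, $v_n\to v$ uniformly on compact sets. Using (\ref{vN}), we obtain two inequalities of distributions:
\begin{eqnarray}
\cN'&\ge&-C(r_0)\,\cN\qquad(r>r_0),\label{ineq1}\\
\cN'&\ge&(L-C(1))\,\cN-L\sum_i\|v_{(i)}\|^2\qquad(r>r(L)).\label{ineq2}
\end{eqnarray}
The constants $C(r_0)$ do not depend on $f$.

By hypothesis $\sum_i\|v_{(i)}\|^2\ll e^{-N_1r}$, where $N_1=2N_0-C$ and $C$ depends only on $G$. By moderate growth, $\cN\ll e^{Nr}$ for some $N$. Take $L'=L-C(1)$ larger than $N$ and $|N_1|$. Multiply (\ref{ineq2}) by $e^{-L'r}$ and integrate from $r$ to $\infty$. This gives $\cN\ll e^{-N_1r}$.

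We choose $N_0$ so that $N_1>C(1)$. Then $e^{C(1)r}\cN(r)$ tends to $0$, while by (\ref{ineq1}) it is non-decreasing for $r\ge1$. So $\cN=0$ for $r\ge1$, and then for all $r>0$ by (\ref{ineq1}). Thus $f=0$ on $\fS_1$, and hence on $X$. \epf

\section{Cusp Forms below the Critical Level}

In this section we show that the bound $\hv$ in Theorem \ref{vanish} is sharp. We use Poincar\'e series attached to a character of $U$ that is non-trivial on all $\ell+1$ simple root groups. Characters of this kind also produce the simple supercuspidal representations of Gross and Reeder \cite{GR}.

Let $\psi$ be the character of $U/U^2=\R^{\ell+1}$ given by $\psi(u_0,\dots,u_\ell)=e^{2\pi i\sum u_j}$. By (\ref{casimir}), the function
\[ \Phi(ue^H)=\psi(u)e^{\rho(H)+kz}v(y,r) \]
is a $\nu$-solution if $v$ satisfies the non-stationary Toda equation
\begin{equation}\label{toda}
2k\,\partial_rv+\Delta_yv-{\mathcal P}v=\nu v,\qquad {\mathcal P}=\sum_{j\in I}c_je^{2\alpha_j(H)},
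\end{equation}
where the $c_j$ are certain positive constants.

\begin{lemma}\label{todalemma}
Let $\re k<0$. For each $v_0\in C_c^\infty(\R^\ell)$, equation (\ref{toda}) has a smooth solution on $r>0$, linear in $v_0$, which tends to $v_0$ in $L^2$ as $r\to0$. For every $A$ there is an $N$ such that $v\ll e^{Nr-A|y|^2}$.
\end{lemma}

\pf Consider the forms $-\frac1{2k}\int(|\nabla v|^2+({\mathcal P}+\nu)|v|^2)\,dy$. Their domain does not depend on $r$. After adding a multiple of $\int|v|^2$, they are bounded and coercive, locally uniformly in $r\ge0$. So the initial value problem has a unique variational solution (\cite{LM}, Chapter 3). Test the equation against $e^{2\phi}v$, where $\phi=\min(A|y|^2,R)$. For $r\ge0$ we have ${\mathcal P}\ge\epsilon e^{\epsilon|y|}$ with $\epsilon>0$, and so
\[ \frac d{dr}\int|e^\phi v|^2\le\int\Big(C+C|\nabla\phi|^2+\re(1/k){\mathcal P}\Big)|e^\phi v|^2\le C_A\int|e^\phi v|^2. \]
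Letting $R\to\infty$ gives the required bound in $L^2$, for every $A$. To pass to a pointwise bound, apply the interior estimates for $2k\partial_r+\Delta_y$ a finite number of times. Each derivative of ${\mathcal P}$ is $O(e^{C(r+|y|)})$, so only a factor of this form is lost. \epf

\begin{theorem}\label{exist}
If $\sigma<\hv$, then for every $\nu$ the cusp forms in $\cA(s,\nu)$ form an infinite dimensional space.
\end{theorem}

\pf With $v$ as in Lemma \ref{todalemma}, put $f(x)=\sum_{\gamma\in U(\Z)\bs\Gamma}\Phi(\gamma x)$. Lemma \ref{red}(2) gives $z(\gamma x)\ge z(x)-|y(\gamma x)|^2/2r$. Fix $r_0$ and take $A>(3\hv-\sigma)/2r_0$. Then for $r\ge r_0$,
\[ |\Phi(\gamma x)|\le Ce^{Nr}e^{(\sigma-3\hv)z(x)}e^{3\rho(H(\gamma x))}. \]
So the series is dominated by $E_{3\rho}$, and $f\in\cA(s,\nu)$ by (\ref{Ebound}) and Lemma \ref{sum}.

Let $U'$ be $U_{(i)}$ or $U^2$, and average $f$ over $U'$. The double coset $U(\Z)\gamma U'(\Z)$ contributes
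\[ \int_{U'_\gamma(\Z)\bs U'}\Phi(\gamma ux)\,du,\qquad U'_\gamma=U'\cap\gamma^{-1}U\gamma. \]
The integral can be computed in a finite dimensional quotient of $U'$, and it vanishes unless $\psi$ is trivial on $U\cap\gamma U'\gamma^{-1}$. Write $\gamma=bwb'$ with $b,b'\in B(\Q)$ and $w\in W$. This group is $b(U\cap wU'w^{-1})b^{-1}$. So the contribution vanishes if some $w^{-1}\alpha_j$ is a root of $U'$. Now
\[ \sum_jn_j\,w^{-1}\alpha_j=\delta=\sum_jn_j\alpha_j. \]
Comparing coefficients of $\alpha_i$, we see that some $w^{-1}\alpha_j$ is always a root of $U_{(i)}$. So $f$ is a cusp form. If $w\ne1$, then some $w^{-1}\alpha_j$ is negative, and a comparison of heights shows that another one has height at least $2$. Hence $f^{[2]}(x)=\sum_{\gamma\in{\bf T}(\Z)}\Phi(\gamma x)$. The $\psi$-component of this sum is a positive multiple of $\Phi$. Thus $v_0\mapsto f$ is injective. \epf

\section{Hecke Operators}

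From now on we assume $\sigma>2\hv$. In this section we define the Hecke operators on $\cA(s,\nu)$ and show that their Satake transforms have no common zero.

Let $p$ be a prime, and let $Y^+=Y\cap\cC_0$. Let $K^0_p\subset K_p$ be the subgroup of polynomial loops. For $\lambda\in Y^+$ and $\mu\in Y$, let $N_{\lambda\mu}$ be the number of cosets $K_p^0g\subset K_p^0p^\lambda K_p^0$ that meet $p^\mu U(\Q_p)$. Write $\be^\mu$ for the basis of $\C[Y]$. The Satake transform is
\[ S_\lambda=\sum_\mu N_{\lambda\mu}\,p^{\rho(\mu)}\be^\mu. \]
Let $W^\lambda$ be the set of shortest representatives for $W$ modulo the stabilizer of $\lambda$. We quote the following from \cite{BK1}, \cite{BKP} (\S7) and, for all root systems, \cite{BPGR}.

\begin{theorem}\label{satake}
The numbers $N_{\lambda\mu}$ are finite, $N_{\lambda\lambda}=1$, and $N_{\lambda\mu}=0$ unless $\lambda-\mu$ is a sum of simple coroots. The series $S_\lambda$ is $W$-invariant. It is a sum $\sum_{w\in W^\lambda}S_{\lambda,w}$ of elements of $\C[Y]$ with non-negative coefficients. Here $S_{\lambda,1}=p^{\rho(\lambda)}\be^\lambda$, and if $w_iw\in W^\lambda$ is longer than $w$, then
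\[ S_{\lambda,w_iw}=\frac{1-p^{-1}\be^{\alpha_i^\vee}}{1-\be^{\alpha_i^\vee}}\,w_iS_{\lambda,w}+\frac{p^{-1}-1}{1-\be^{\alpha_i^\vee}}\,S_{\lambda,w}. \]
\end{theorem}

Under the substitution $\be^\mu\mapsto p^{\rho(\mu)}$, the two fractions become $0$ and $p^{-1}$. Since $W$ has polynomial growth, we get
\begin{equation}\label{mass}
\sum_\mu N_{\lambda\mu}\,p^{-2\rho(\lambda-\mu)}=\sum_{w\in W^\lambda}p^{-l(w)}<\infty.
\end{equation}

\begin{lemma}\label{cosets}
The cosets in $\Gamma\bs\Gamma p^\lambda\Gamma$ have representatives $b=p^\mu u$ with $u\in U(\Z[1/p])$. Each $\mu$ occurs $N_{\lambda\mu}$ times.
\end{lemma}

\pf Consider a coset $K_pp^\lambda g=K_pb$, with $g\in K_p$ and $b\in B(\Q_p)$. Let $u\in U(\Z_p)$ be congruent to $1$ modulo $(p^N,t^N)$, in a faithful representation of $G_0$. The entries of $gug^{-1}-1$ lie in $t^{-C}(p^N,t^N)\Z_p[[t]]$. Conjugation by $p^\lambda$ multiplies the coefficients of $t^j$ by $p^{\delta(\lambda)j+O(1)}$. So for large $N$ the element $bub^{-1}$ is integral, and lies in $U(\Z_p)$. Thus each coset has an open stabilizer in $U(\Z_p)$.

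Now $K_p$ is the product of ${\bf T}(\Z_p)$, which fixes the coset $K_pp^\lambda$, and the group generated by $U(\Z_p)$ and the $w_i$. So a subgroup of $K_p$ that contains the $w_i$ and a dense subgroup of $U(\Z_p)$ is transitive on $K_p\bs K_pp^\lambda K_p$. This applies to $\Gamma$ and to $K_p^0$. Hence both $\Gamma\bs\Gamma p^\lambda\Gamma$ and $K_p^0\bs K_p^0p^\lambda K_p^0$ map onto $K_p\bs K_pp^\lambda K_p$. The second map is clearly injective. So is the first, because by (\ref{rational}) an element of $G(\Q)$ that lies in $K_{p'}$ for all primes $p'$ is in $\Gamma$. Finally, by (\ref{rational}) each coset has a representative in $B(\Q)$, and this representative is integral away from $p$. \epf

For a left $\Gamma_\emptyset$-invariant function $\varphi$ we define
\[ T_\lambda\varphi(x)=\sum_b\varphi(bx), \]
where $b$ runs through the representatives in Lemma \ref{cosets}. They also represent $\Gamma_J\bs(P_J(\Q)\cap\Gamma p^\lambda\Gamma)$. So $T_\lambda$ preserves invariance under $\Gamma$ and under $\Gamma_J$. Under absolute convergence we have
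\begin{equation}\label{commute}
T_\lambda E_J(\varphi)=E_J(T_\lambda\varphi),\qquad (T_\lambda f)_J=T_\lambda(f_J),\qquad (T_\lambda f)^{[n]}=T_\lambda(f^{[n]}).
\end{equation}
Indeed, by (\ref{rational}) both sides of the first identity equal the sum of $\varphi(gx)$ over $\Gamma_J\bs\Gamma p^\lambda\Gamma$. For the others, let $U'$ be $U_J$ or $U^n$. The orbits of $U'(\Z)$ on the cosets are finite, since the $N_{\lambda\mu}$ are finite. Let $\Gamma'$ be the stabilizer of $\Gamma b$. The map $u\mapsto bub^{-1}$ from $\Gamma'\bs U'$ to $U'(\Z)\bs U'$ preserves the invariant probability measures. So the mean of $f(bux)$ is the mean of $f(ubx)$.

If $\xi$ is a Godement weight, then $\sum_\mu N_{\lambda\mu}p^{\xi(\mu)}$ is finite by (\ref{mass}). This number is the eigenvalue of $T_\lambda$ on $e^{\xi(H)}$, and hence on $E_\xi$. By (\ref{Ebound}), condition (2) of Definition \ref{defaut} says that $f\ll E_\xi$ for $\xi=(\sigma/\hv)\rho+N\delta$ and some $N$. So $T_\lambda f$ converges absolutely, uniformly on compact sets by Dini's theorem, and has moderate growth. With (\ref{commute}) this shows that $T_\lambda$ acts on $\cA(s,\nu)$.

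\begin{defn}
A form $f\in\cA(s,\nu)$ is Hecke-finite at $p$ if it lies in a finite dimensional subspace that is stable under all the operators $T_\lambda$ at $p$.
\end{defn}

Let $\cX$ be the set of homomorphisms $\chi:Y\to\C^*$ with $\chi(c)=p^k$. We regard $\be^\mu$ as the function $\chi\mapsto\chi(\mu)$. Then $\cX=\cX_0\times\C^*$, where $\cX_0={\rm Hom}(Q^\vee,\C^*)$ and the second coordinate is $\chi(d)$. Since $\re k>0$, we are in the classical situation of \cite{Lo} and \cite{Kac}, Chapter 13. The quotient of $\cX_0$ by the translations $Q^\vee\subset W$ is an abelian variety $\mathcal E$, and $\cX/Q^\vee$ is the complement of the zero section in ${\mathcal L}^{-1}$, for an ample line bundle $\mathcal L$ on $\mathcal E$.

The sections of ${\mathcal L}^n$ are the {\it theta functions of degree $n$}. They are the $Q^\vee$-invariant holomorphic functions on $\cX$ that are homogeneous of degree $n$ in $\chi(d)$. The $W$-invariant ones are spanned by the absolutely convergent series
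\[ \vartheta_\mu=p^{-k\rho(\mu)/\hv}\sum_{\mu'\in W\mu}\be^{\mu'},\qquad\mu\in Y^+,\ \delta(\mu)=n. \]
The function $\vartheta_\mu$ depends only on $\mu$ modulo $\Z c$, so there are finitely many of them.

We now fix a multiple $n$ of $2|W_0|$ such that for each $i$ there is $\lambda_i\in Y\cap\fa_{(i)}$ with $\delta(\lambda_i)=n$. Let $T_1,\dots,T_m$ and $S_1,\dots,S_m$ be the $T_\lambda$ and $S_\lambda$ for a set of representatives of $\{\lambda\in Y^+\mid\delta(\lambda)=n\}$ modulo $\Z c$.

\begin{lemma}\label{nozero}
Each $S_\lambda$ converges absolutely on $\cX$ to a theta function. If $p>2\ell+1$, then $S_1,\dots,S_m$ have no common zero on $\cX$, and for each finite set $\Sigma\subset\C$ the set
\[ \cX_\Sigma=\{\chi\in\cX\mid S_j(\chi)\in\Sigma\mbox{ for all }j\} \]
is a finite union of $W$-orbits.
\end{lemma}

\pf By $W$-invariance,
\[ p^{-s\rho(\lambda)/\hv}S_\lambda=\vartheta_\lambda+\sum_{\mu\in Y^+,\ \mu\ne\lambda}N_{\lambda\mu}\,p^{-s\rho(\lambda-\mu)/\hv}\vartheta_\mu. \]
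By (\ref{mass}), the absolute values of the coefficients in the sum add up to at most $\sum_{w\ne1}p^{-l(w)}$. This proves convergence. There are at most $(\ell+1)\ell^{j-1}$ elements of length $j$. So for $p>2\ell+1$ the bound is at most $(\ell+1)/(p-\ell)<1$. The matrix that expresses the $S_j$ in terms of the $\vartheta_\mu$ is then diagonally dominant. Hence the $S_j$ span the $W$-invariant theta functions of degree $n$.

Since $n/|W_0|\ge2$, the bundle ${\mathcal L}^{n/|W_0|}$ has no base points. Given $\chi$, it has a section that vanishes nowhere on $W_0\chi$. The product of its $W_0$-translates is invariant, has degree $n$, and is non-zero at $\chi$. So the $S_j$ have no common zero. They define a morphism ${\mathcal E}\to{\mathbb P}^{m-1}$, which is finite because $\mathcal L$ is ample. Therefore the map $(S_j):\cX/Q^\vee\to\C^m$ has finite fibers. \epf

\section{Asymptotic Expansion of Constant Terms}

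In this section we show that the constant terms of a Hecke-finite form have asymptotic expansions, as $r\to\infty$, in classical automorphic forms.

\medskip

\noindent{\bf 6.1. Hecke operators on Levi subgroups.} Let $\cF_J$ be the space of continuous functions of level $s$ on
\[ \Gamma_JU_J\bs G/K=M_J(\Z)\bs M_J/(K\cap M_J). \]
We also allow functions that are defined only for large $r$. Moderate growth in the classical sense means a bound $Ce^{\sigma z+N(|y|+|r|)}$ on all of $G/K$. Let $\cA_J\subset\cF_J$ be the space of classical automorphic forms on $M_J$ that are $\nu$-solutions.

By the classical Satake isomorphism and strong approximation, the Hecke algebra of $M_J(\Z)$ at $p$ is $\cH_J=\C[Y]^{W_J}$. We normalize the isomorphism as follows. The operator $\varphi\mapsto\sum c_b\varphi(bx)$, with $b\in p^{\mu_b}U(\Q)$, corresponds to $\sum c_bp^{\rho(\mu_b)}\be^{\mu_b}$. Then $\be^c$ acts on $\cF_J$ by $p^k$, and the inclusions $\cH_J\subset\cH_{J'}$ for $J'\subset J$ are compatible with constant terms. If $\varphi\in\cA_J$, the module $\cH_J\varphi$ is finite dimensional \cite{HC}. The points of $\cX$ that lie over its support are the {\it Satake parameters} of $\varphi$.

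For $\beta\in Y$ put $\la\beta\ra=|W_J|^{-1}\sum_{w\in W_J}\be^{w\beta}\in\cH_J$. A {\it Gaussian series} is a series
\[ g=\sum_{\beta\in Q^\vee}g_\beta\be^{\beta+n'd},\qquad n'\ge0,\qquad \|g\|_\epsilon:=\sup_\beta|g_\beta|e^{\epsilon|\beta|^2}<\infty\mbox{ for some }\epsilon>0, \]
viewed as a function on $\cX$. Theta functions are Gaussian series. We set
\[ g^\natural\varphi=\sum_\beta g_\beta\,\la\beta+n'd\ra\varphi. \]

\begin{lemma}\label{gauss}
Let $\varphi\in\cF_J$ satisfy $|\varphi|\le e^{\sigma z+N(r+|y|^2/r)}$ for $r\ge r_0$.
\newline (1) There are $r_1$ and $C$, depending on $\varphi$ and $g$ only through $N,r_0,\epsilon,n'$, such that for $r\ge r_1$ the series $g^\natural\varphi$ converges absolutely, locally uniformly, and
\[ |g^\natural\varphi|\le C\|g\|_\epsilon\,e^{\sigma z+2N(r+|y|^2/r)}. \]
(2) If $g'$ is a $W_J$-invariant Gaussian series, then $(gg')^\natural\varphi=g^\natural g'^\natural\varphi$ for large $r$, with the same uniformity.
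\newline (3) If $T_\lambda\varphi$ converges absolutely, it equals $S_\lambda^\natural\varphi$ for large $r$.
\newline (4) If $\varphi\in\cA_J$, then (3) holds for all $r$. The operator $S_\lambda^\natural$ acts on $\cH_J\varphi$, and its eigenvalues are the values of $S_\lambda$ at the Satake parameters of $\varphi$.
\end{lemma}

\pf The ring $\C[Y]$ is a finite $\cH_J$-module. Choose generators $u_1=1,u_2,\dots$, and write $\be^{\pm\beta_j}u_a=\sum_b h^{\pm}_{jab}u_b$ for a basis $\beta_j$ of $Y$. Iterating and averaging over $W_J$, we express $\la\beta\ra$ as a sum of $e^{O(1+|\beta|)}$ products of $O(1+|\beta|)$ elements from a fixed finite subset of $\cH_J$. Here $|\cdot|$ is any norm on $\fa$. Hence $\la\beta\ra\varphi(x)=\sum c_b\varphi(bx)$ with
\[ \sum|c_b|\le e^{C(1+|\beta|)},\qquad|\mu_b|\le C(1+|\beta|). \]
As $\cH_J$ is graded by $\delta$, we may assume $\delta(\mu_b)=\delta(\beta)$. So $g^\natural\varphi$ is dominated by
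\[ C\|g\|_\epsilon\,e^{\sigma z+Nr+2N|y|^2/r}\sum_\beta e^{-\epsilon|\beta|^2+C|\beta|+CN|\beta|^2/r}, \]
which proves (1). Part (2) follows from absolute convergence and the identity $\la\beta\ra\la\beta'\ra=|W_J|^{-1}\sum_w\la\beta+w\beta'\ra$.

On $\cF_J$ the operator $T_\lambda$ is a sum of double coset operators of $M_J$, with non-negative multiplicities. Each of these is a combination of the $\la\mu\ra$ with non-negative coefficients, and their Satake transforms add up to $S_\lambda$. The sum $\sum_\mu N_{\lambda\mu}p^{\rho(\mu)}|\la\mu\ra\varphi|$ converges for large $r$, because $S_\lambda$ is still a Gaussian series when $k$ is replaced by $\re k$. So we may rearrange, and (3) follows.

In (4), the norm of $\la\beta\ra$ on the finite dimensional space $\cH_J\varphi$ is $e^{O(1+|\beta|)}$. So all these series converge in ${\rm End}(\cH_J\varphi)$. The eigenvalues are read off in a basis that makes $\cH_J$ triangular. \epf

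The proof of the next lemma is postponed to Section 8.

\begin{lemma}\label{classical}
Let ${\mathcal I}\subset\cH_{(i)}$ be an ideal of finite codimension. The $\nu$-solutions in $\cF_{(i)}$ that have moderate growth and are killed by $\mathcal I$ form a finite dimensional subspace of $\cA_{(i)}$.
\end{lemma}

\noindent{\bf 6.2. The expansion.} We now fix a prime $p>2\ell+1$ and a finite set $\Sigma\subset\C$. Consider the finite dimensional subspaces $V\subset\cA(s,\nu)$ that are stable under $T_1,\dots,T_m$ and on which these operators have all their eigenvalues in $\Sigma$. Their union is a vector space $\cA_\Sigma$. Every form that is Hecke-finite at $p$ lies in some $\cA_\Sigma$. For a given $i$, let $\tau=\be^{\lambda_i}\in\cH_{(i)}$, so that
\[ \tau\varphi(x)=p^{-\rho(\lambda_i)}\varphi(p^{\lambda_i}x). \]
The central element $p^{\lambda_i}$ of $M_{(i)}$ increases $r$ by $n\log p$.

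\begin{theorem}\label{expansion}
Let $f\in\cA_\Sigma$ and $i\in I$. There are unique forms $f_{i,\zeta}\in\cA_{(i)}$, $\zeta\in\C^*$, with the following properties.
\newline (1) A power of $\tau-\zeta$ kills $f_{i,\zeta}$. For each $\epsilon>0$, only finitely many $f_{i,\zeta}$ with $|\zeta|\ge\epsilon$ are non-zero.
\newline (2) For each $A$ and all sufficiently small $\epsilon$,
\[ f_{(i)}-\sum_{|\zeta|\ge\epsilon}f_{i,\zeta}=O(e^{\sigma z-Ar})\qquad(|y|\le Ar,\ r\to\infty). \]
Moreover, the Satake parameters of $f_{i,\zeta}$ lie in $\cX_\Sigma$.
\end{theorem}

\pf For fixed $x$, the sequence $q\mapsto\tau^qf_{i,\zeta}(x)$ is $\zeta^q$ times a polynomial in $q$. An asymptotic expansion in such sequences is unique. This proves uniqueness.

For existence, let $f\in V$, with $V$ as above. The functions $g_j=\be^{-\lambda_i}S_j$ have degree $0$, so they are holomorphic functions on $\cX_0\cong(\C^*)^\ell$. They are $W_{(i)}$-invariant. Put $|g|^2=\sum|g_j|^2$. For $\chi\in\cX$ let $\xi=\log_p|\chi|\in\fa^*$. The function
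\[ p^{-n(\xi,\xi)/\re k}\sum_j|S_j(\chi)|^2 \]
descends to the compact space $\mathcal E$, and it has no zero by Lemma \ref{nozero}. Hence $\log|g|$ differs by a bounded function from a quadratic polynomial in $\log|\chi|\in\R^\ell$ with positive definite leading part.

Let $\cB_a$ be the Hilbert space of holomorphic functions $b$ on $\cX_0$ with $\int|b|^2|g|^{-2a}d^*\chi<\infty$, where $d^*\chi$ is Haar measure. Put $\cB=\cB_{\ell+1}$. This space contains the Laurent polynomials. By Cauchy's estimates its elements are Gaussian series, with $\|b\|_{\epsilon_0}\le C\|b\|$ for a fixed $\epsilon_0>0$. Since $|g|\to\infty$ at infinity, Montel's theorem shows that the inclusion $\cB\to\cB_{\ell+2}$ is compact.

We use Skoda's division theorem (\cite{Sk}, Th\'eor\`eme 1) in the following form. Let $g_1,\dots,g_m,b$ be holomorphic and $\phi$ plurisubharmonic on a pseudoconvex open subset of $\C^\ell$, and let $a>\ell$. If $\int|b|^2|g|^{-2a-2}e^{-\phi}<\infty$, then $b=\sum g_jb_j$ with $b_j$ holomorphic and $\int|b_j|^2|g|^{-2a}e^{-\phi}<\infty$. Haar measure on $(\C^*)^\ell$ is $e^{-\phi}$ times Lebesgue measure, with $\phi$ pluriharmonic. So the bounded map
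\[ \cB^m\to\cB_{\ell+2},\qquad(b_j)\mapsto\sum g_jb_j, \]
is onto, and has a bounded right inverse. Composing it with the inclusion, we get {\it compact} operators $R_j$ on $\cB$ with $b=\sum_jg_jR_jb$. Then
\[ R=\sum_jR_j\otimes T_j \]
is a compact operator on $\cB\otimes V$.

By Lemma \ref{red}(2) and (3), each $f'\in V$ satisfies $f'\ll e^{\sigma z+Nr+\sigma|y|^2/2r}$ on $X$, and so does $f'_{(i)}$. Define $\ev(b\otimes f')=b^\natural f'_{(i)}$. By Lemma \ref{gauss}, there are $C,N,r_1$ such that
\begin{equation}\label{evbound}
|\ev({\bf b})|\le C\|{\bf b}\|\,e^{\sigma z+N(r+|y|^2/r)}\qquad({\bf b}\in\cB\otimes V,\ r\ge r_1).
\end{equation}
Each $\ev({\bf b})$ is a locally uniform limit of $U_{(i)}$-invariant $\nu$-solutions, and hence is a $\nu$-solution. By Lemma \ref{gauss} and (\ref{commute}), after enlarging $r_1$,
\[ \tau\,b^\natural f'_{(i)}=\sum_j(R_jb)^\natural S_j^\natural f'_{(i)}=\sum_j(R_jb)^\natural(T_jf')_{(i)}. \]
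In other words,
\begin{equation}\label{intertwine}
\tau\circ\ev=\ev\circ R.
\end{equation}

For $\zeta\ne0$ let $\Pi_\zeta$ be the Riesz projection of $R$. It has finite rank. We define
\[ f_{i,\zeta}=\ev\,\Pi_\zeta(1\otimes f). \]
Then (1) follows from (\ref{intertwine}). Put ${\bf b}_\epsilon=1\otimes f-\sum_{|\zeta|\ge\epsilon}\Pi_\zeta(1\otimes f)$, so that $\|R^q{\bf b}_\epsilon\|=o(\epsilon^q)$. Given $x$ with $|y|\le Ar$ and $r$ large, write $x=p^{q\lambda_i}x'$ with $q=\lfloor r/(2n\log p)\rfloor$. Then $r(x')\ge r/2$ and $H(x)-H(x')=O(r)$. By (\ref{evbound}) and (\ref{intertwine}),
\[ \ev({\bf b}_\epsilon)(x)=p^{q\rho(\lambda_i)}\,\ev(R^q{\bf b}_\epsilon)(x')=O(\epsilon^qe^{\sigma z+C_Ar}), \]
where $C_A$ does not depend on $\epsilon$. This proves (2).

It remains to study $f_{i,\zeta}$. The recurrence in (1) extends it to a $\nu$-solution on all of $G/K$. Its translates under $\tau^{\pm1}$ span a finite dimensional space. So $|f_{i,\zeta}(x)|$ is at most $Ce^{Cq}$ times the value at $p^{q\lambda_i}x$ of the exponential in (\ref{evbound}). Taking $q$ to be about $C(1+|y|+|r|)$, we see that $f_{i,\zeta}$ has moderate growth.

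Let $g$ be a Gaussian series, at $p$ or at any other prime. We claim that
\begin{equation}\label{transfer}
g^\natural f_{(i)}=\ev({\bf b})\quad\Longrightarrow\quad g^\natural f_{i,\zeta}=\ev(\Pi_\zeta{\bf b})\qquad\mbox{for large }r.
\end{equation}
Indeed, $g^\natural$ commutes with $\tau$, and $g^\natural\ev(R^q{\bf b}_\epsilon)(x)=o(\epsilon^q)$ by (\ref{evbound}) and Lemma \ref{gauss}(1). So both sides of the conclusion give the $\zeta$-term in the expansion of the sequence $\tau^qg^\natural f_{(i)}(x)$.

Let $\cH^0$ be the part of degree $0$ of $\cH_{(i)}$. By (\ref{transfer}), $f_{i,\zeta}$ is killed by those $h\in\cH^0$ for which $\Pi_\zeta(h\otimes V)=0$. They form a subspace of finite codimension. It is also killed by $(\tau-\zeta)^{{\rm rank}\,\Pi_\zeta}$. Since $\cH_{(i)}$ is finite over $\cH^0[\tau^{\pm1}]$, these elements generate an ideal ${\mathcal I}_{i,\zeta}$ of finite codimension. So $f_{i,\zeta}\in\cA_{(i)}$ by Lemma \ref{classical}.

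Finally, (\ref{transfer}) gives $S_j^\natural f_{i,\zeta}=(T_jf)_{i,\zeta}$. Hence the characteristic polynomial of $T_j$ on $V$, evaluated at $S_j^\natural$, kills $\cH_{(i)}f_{i,\zeta}$. By Lemma \ref{gauss}(4), the Satake parameters lie in $\cX_\Sigma$. \epf

\noindent{\bf 6.3. Exponents.} Each $\varphi\in\cA_J$ is a finite sum of components $\varphi_\mu\in\cA_J$, indexed by complex linear forms $\mu$ on $\fa_J$, such that $e^{-\mu(H)}\varphi_\mu(e^Hx)$ is a polynomial in $H\in\fa_J$. For $f\in\cA_\Sigma$ and $J\subset(i)$ we define
\[ f_{J,\mu}=((f_{i,\zeta})_J)_\mu,\qquad\zeta=p^{(\mu-\rho)(\lambda_i)}. \]
For any other $\zeta$ this component is zero. The form $f_{J,\mu}$ is linear in $f$.

\begin{lemma}\label{read}
The form $f_{J,\mu}$ does not depend on $i$. Let $\varphi\in\cA_J$, $b\in\R$, and $H_1\in\fa_J$ with $\delta(H_1)>0$. Suppose that
\[ (f_J-\varphi)(e^{qH}x)=O(e^{bq})\qquad(q\to+\infty,\ q\in\R) \]
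for each $x$ and each $H\in\fa_J$ near $H_1$. Then $f_{J,\mu}=\varphi_\mu$ whenever $\re\mu(H_1)>b$.
\end{lemma}

\pf The estimate in Theorem \ref{expansion}(2) is preserved by averaging over $U_J$. So in the hypothesis we may replace $f_J$ by $\sum_{|\zeta|\ge\epsilon}(f_{i,\zeta})_J$, for all small $\epsilon$. The difference is then an exponential polynomial on $\fa_J$. Choose $H$ near $H_1$ at which its exponents take distinct values, and the conclusion follows. For independence of $i$, take for $\varphi$ the finite sum attached to another index, and take $b$ very negative. \epf

From the definition, for $J'\subset J$ we have
\begin{equation}\label{trans}
f_{J',\mu'}=((f_{J,\mu})_{J'})_{\mu'},\qquad\mu=\mu'|_{\fa_J}.
\end{equation}
The Satake parameters of $f_{J,\mu}$ lie in $\cX_\Sigma$. For $\beta\in Y\cap\fa_J$, the operator $\be^\beta$ has the generalized eigenvalue $p^{(\mu-\rho)(\beta)}$ on $f_{J,\mu}$. So
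\begin{equation}\label{realpart}
f_{J,\mu}\ne0\quad\Longrightarrow\quad\re\mu=(\rho+\log_p|\chi|)|_{\fa_J}\ \mbox{ for some }\chi\in\cX_\Sigma.
\end{equation}
Since $\re\mu$ determines $|\zeta|$, a given $f$ has only finitely many non-zero $f_{J,\mu}$ with a given $\re\mu$.

We call $(J,\mu)$ a {\it cuspidal exponent} of $f$ if $f_{J,\mu}$ has a non-zero cuspidal component on $M_J$. For $J=\emptyset$ this just means $f_{J,\mu}\ne0$. The cuspidal exponents of a classical form are defined in the same way, from its constant terms. By (\ref{trans}), those of $f_{i,\zeta}$ and of $f_{J,\mu}$ are among those of $f$.

\section{Completeness of Eisenstein Series}

In this section we prove the main theorem. We attach a height to each cuspidal exponent, and show that the largest height can be lowered by subtracting Eisenstein series. We begin with a consequence of the standard bound for classical automorphic forms.

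\begin{lemma}\label{growth}
Let $\varphi\in\cA_J$, let $J\subset I'\subset I$, and let $\xi\in\fa^*$ satisfy $\xi(c)=\sigma$. Suppose that for each cuspidal exponent $(J',\mu)$ of $\varphi$ we have $\re\mu\le\xi$ on the cone $\{H\in\fa_{J'}\mid\alpha_j(H)\ge0\mbox{ for }j\in I'\}$. Then for each $a$ there are $C$ and $N$ such that
\[ |\varphi|\le C(1+|y|+|r|)^Ne^{\xi(H)}\quad\mbox{when }\alpha_j(H)\ge-a\mbox{ for all }j\in I'. \]
\end{lemma}

\pf We may assume $z=0$. Let $H_{J'}$ be the orthogonal projection of $H$ to $\fa_{J'}$. By \cite{MW}, Lemma I.4.1, on a Siegel set of $M_J$ and for every $A$,
\[ |\varphi|\le C_A(1+|H|)^N\sum_{(J',\mu)}e^{\re\mu(H_{J'})-A|H-H_{J'}|}, \]
where the sum is over the cuspidal exponents. The $\alpha_j$ are linearly independent. So $H$ is within distance $O(1+|H-H_{J'}|)$ of the cone in the statement. Now take $A$ large. \epf

Let $\cD$ be the set of $H\in\cC_0$ with $r=1$ and $(H,H)=0$. Its points are $y-\frac12|y|^2c+d$, with $y$ in a closed alcove. Put $\eta=\sigma-2\hv>0$. For a linear form $\mu$ on $\fa_J$ with $\mu(c)=s$, we define the {\it height}
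\[ \kappa(J,\mu)=\max_{H\in\cD\cap\fa_J}(\re\mu-2\rho)(H). \]
As a function of $y$, the expression on the right is an affine function minus $\eta|y|^2/2$. So the maximum is attained at a single point, which we call the {\it peak} of $(J,\mu)$. This is a version of Langlands' retraction to the dominant chamber.

If $\xi\in\fa^*$ and $\xi(c)>0$, then $\max_{\cD}w\xi\to-\infty$ as $l(w)\to\infty$, because a translation by $\beta$ changes $\xi(H)$ by $-\xi(c)|\beta|^2/2+O(|\beta|)$. So (\ref{realpart}) and Lemma \ref{nozero} give the following finiteness property.

\medskip

\noindent$(*)$ For each $\kappa$, there are only finitely many pairs $(J,\re\mu)$ of height at least $\kappa$ such that $f_{J,\mu}\ne0$ for some $f\in\cA_\Sigma$.

\medskip

Let $\kappa(f)$ be the largest height of a cuspidal exponent of $f$, or $-\infty$ if there is none.

\begin{lemma}\label{low}
There is a number $\kappa_0=\kappa_0(s,\nu)$ such that $f\in\cA_\Sigma$ and $\kappa(f)<\kappa_0$ imply $f=0$.
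\end{lemma}

\pf Let $C_0$ be the maximum of $2\rho-\sigma\Lambda_0$ on $\cD$, and put $\kappa_0=-N_0-1-C_0$. Let $\xi=\sigma\Lambda_0-(N_0+1)\delta$. If $\kappa(f)<\kappa_0$, each cuspidal exponent $(J,\mu)$ satisfies $\re\mu\le\xi$ on $\cD\cap\fa_J$. The two sides agree on $c$, so the inequality holds on all dominant elements of $\fa_J$. By Lemma \ref{growth} with $I'=I$, each $f_{i,\zeta}$ is $\ll e^{\sigma z-N_0r}$ on $\fS_2$. By Theorem \ref{expansion}(2), the same holds for $f_{(i)}$. Now apply Theorem \ref{vanish}. \epf

We say that $\varphi\in\cA_J$ is {\it in the Godement range} if there are a constant $C$ and finitely many Godement weights $\xi$, with $\xi(c)=\sigma$, such that
\begin{equation}\label{godement}
|\varphi(x)|\le C\sum_\xi\ \sum_{\gamma\in\Gamma_\emptyset\bs\Gamma_J}e^{\xi(H(\gamma x))}.
\end{equation}
Then $E_J(\varphi)$ is dominated by $C\sum E_\xi$, and it lies in $\cA(s,\nu)$ by Lemma \ref{sum}. The inner sums in (\ref{godement}) are Hecke eigenfunctions, so every element of $\cH_J\varphi$ is in the Godement range. By (\ref{commute}) and Lemma \ref{gauss}(4), the finite dimensional space $E_J(\cH_J\varphi)$ is stable under the $T_\lambda$. This holds at every prime, so $E_J(\varphi)$ is Hecke-finite at every prime. If the Satake parameters of $\varphi$ at $p$ lie in $\cX_\Sigma$, then $E_J(\varphi)\in\cA_\Sigma$.

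\begin{lemma}\label{step}
Let $f\in\cA_\Sigma$ be non-zero. There is a finite sum $E\in\cA_\Sigma$ of series $E_J(\varphi)$, with $\varphi\in\cA_J$ in the Godement range, such that $\kappa(f-E)<\kappa(f)$.
\end{lemma}

\pf Put $\kappa=\kappa(f)$, which is finite by Lemma \ref{low}. Let $\cD_*\subset\cD$ be the finite set of peaks of the cuspidal exponents of $f$ of height $\kappa$. For $H_*\in\cD_*$ put
\[ J_*=\{j\mid\alpha_j(H_*)=0\},\qquad\Lambda_*=\eta\,(H_*,\cdot)+\kappa\delta. \]
Then $\Lambda_*(c)=\eta$. The number $\Lambda_*(\alpha_j^\vee)$ is zero for $j\in J_*$ and positive for $j\notin J_*$. Also
\begin{equation}\label{Lstar}
\Lambda_*(H)=\kappa-\tfrac12\eta|y-y_*|^2\qquad(H\in\cD).
\end{equation}

Suppose that $(J,\mu)$ has height $\kappa$ and peak $H_*$, so that $J\subset J_*$. The linear form $L=\re\mu-2\rho-\Lambda_*$ on $\fa_J$ kills $c$. On $\cD\cap\fa_J$ it is therefore an affine function of $y$. It vanishes at $y_*$, and it is at most $\eta|y-y_*|^2/2$ by (\ref{Lstar}). The face is convex, so $L\le0$ on it. Since $y_*$ is interior to the face of type $J_*$, $L$ vanishes on that face. Consequently
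\begin{equation}\label{retract}
L=0\ \mbox{ on }\fa_{J_*},\qquad L\le0\ \mbox{ on }\{H\in\fa_J\mid\alpha_j(H)\ge0\mbox{ for }j\in J_*\}.
\end{equation}

Let $\varphi_*\in\cA_{J_*}$ be the sum of the finitely many non-zero $f_{J_*,\mu}$ with $\re\mu=(\Lambda_*+2\rho)|_{\fa_{J_*}}$. A cuspidal exponent $(J,\mu)$ of $\varphi_*$ is a cuspidal exponent of $f$ with $(\re\mu-2\rho)(H_*)=\kappa$. So it has height $\kappa$ and peak $H_*$. By (\ref{retract}) and Lemma \ref{growth},
\[ |\varphi_*|\le C(1+|y|+|r|)^Ne^{(\Lambda_*+2\rho)(H)}\quad\mbox{when }\alpha_j(H)\ge-1\mbox{ for all }j\in J_*. \]
Let $l_1,l_2,\dots$ be a basis of the linear forms on $\fa$ that kill $c$ and the $\alpha_j^\vee$, $j\in J_*$. For small $\epsilon>0$, the finitely many weights
\begin{equation}\label{xi}
\xi=\Lambda_*+2\rho+\epsilon(\rho_{J_*}\pm l_1\pm l_2\pm\cdots)
\end{equation}
are Godement weights. On the above Siegel set of $M_{J_*}$ we have $|\varphi_*|\le C_\epsilon\sum_\xi e^{\xi(H)}$. This set meets every $\Gamma_{J_*}$-orbit. So (\ref{godement}) holds for $\varphi_*$, with the weights (\ref{xi}) and for every small $\epsilon$. Hence $E_*=E_{J_*}(\varphi_*)$ lies in $\cA_\Sigma$. We put $E=\sum_{H_*\in\cD_*}E_*$ and $f'=f-E$.

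Let $H_1\in\cD$ and $J_1=\{j\mid\alpha_j(H_1)=0\}$. Let $\mu_1$ be a linear form on $\fa_{J_1}$ with $(\re\mu_1-2\rho)(H_1)\ge\kappa$. We compute $(E_*)_{J_1,\mu_1}$ by Lemma \ref{read}. The points $e^{qH}x$ in that lemma stay in some $\fS_a$, because $H$ is dominant.

If $H_1\ne H_*$, then by (\ref{Lstar}) we have $\xi(H_1)<\re\mu_1(H_1)$ for small $\epsilon$. So (\ref{Ebound}) gives $(E_*)_{J_1,\mu_1}=0$.

If $H_1=H_*$, we bound $E_*-\varphi_*$ by (\ref{Etail}), with $b=\frac12\min_{j\notin J_*}\Lambda_*(\alpha_j^\vee)$. For $j\notin J_*$ and small $\epsilon$ we have $(\xi-b\alpha_j)(H_1)<\re\mu_1(H_1)$. So $(E_*)_{J_1,\mu_1}=(\varphi_*)_{\mu_1}$.

It follows that $f'_{J_1,\mu_1}=f_{J_1,\mu_1}$, with one exception. If $H_1=H_*\in\cD_*$ and $\re\mu_1=(\Lambda_*+2\rho)|_{\fa_{J_*}}$, then $f'_{J_1,\mu_1}=0$.

Now suppose that $f'$ has a cuspidal exponent $(J,\mu)$ of height at least $\kappa$. Let $H_1$ be its peak, and put $\mu_1=\mu|_{\fa_{J_1}}$. By (\ref{trans}), $f'_{J_1,\mu_1}\ne0$. So we are not in the exceptional case, and (\ref{trans}) gives $f'_{J,\mu}=f_{J,\mu}$. Then $(J,\mu)$ is a cuspidal exponent of $f$. Its height is therefore $\kappa$, and $H_1\in\cD_*$. By (\ref{retract}) we are in the exceptional case after all. This contradiction shows that $\kappa(f')<\kappa$. \epf

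We can now prove the main result.

\begin{theorem}\label{main}
Let $\re s>2\hv$ and $\nu\in\C$, and let $p>2\ell+1$ be a prime.
\newline (1) A form $f\in\cA(s,\nu)$ is Hecke-finite at $p$ if and only if it is a finite sum of absolutely convergent Eisenstein series
\[ E_J(\varphi)(x)=\sum_{\gamma\in\Gamma_J\bs\Gamma}\varphi(\gamma x), \]
where $J$ is a proper subset of $I$ and $\varphi\in\cA_J$ is in the Godement range. In this case $f$ is Hecke-finite at every prime.
\newline (2) Each joint eigenspace in $\cA(s,\nu)$ of the Hecke operators at $p$ is finite dimensional.
\newline (3) Let $f\in\cA(s,\nu)$ be a non-zero eigenform of the Hecke operators at all primes. Then there is a cuspidal Hecke eigenform on some $M_J$, with Satake parameters $\chi_{p'}$, such that for every prime $p'$ the eigenvalue on $f$ of the operator $T_\lambda$ at $p'$ is $S_\lambda(\chi_{p'})$.
\end{theorem}

\pf (1) We have seen that these Eisenstein series are Hecke-finite at every prime. Conversely, a form that is Hecke-finite at $p$ lies in some $\cA_\Sigma$. Apply Lemma \ref{step} repeatedly. By $(*)$, only finitely many heights $\ge\kappa_0$ occur in $\cA_\Sigma$. So after finitely many steps we reach a form of height less than $\kappa_0$, which is zero by Lemma \ref{low}.

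(2) For $f$ in the eigenspace we may take $V=\C f$ in the proof of Theorem \ref{expansion}. The operator $R$ and the ideals ${\mathcal I}_{i,\zeta}$ then do not depend on $f$. By $(*)$ there is an $\epsilon>0$ such that the exponents of height $\ge\kappa_0$ occur only in the $f_{i,\zeta}$ with $|\zeta|\ge\epsilon$. By Lemma \ref{low}, the linear map $f\mapsto(f_{i,\zeta})_{i\in I,\,|\zeta|\ge\epsilon}$ is injective. By Lemma \ref{classical}, its image is finite dimensional.

(3) By Lemma \ref{low}, some $f_{i,\zeta}$ is non-zero. By (\ref{transfer}), each $S_\lambda^\natural$, at any prime, acts on it by the eigenvalue of $T_\lambda$ on $f$. The same then holds on the finite dimensional space generated by $f_{i,\zeta}$ under all Hecke operators of $M_{(i)}$. Take a joint eigenform in this space. One of its constant terms, along some $J\subset(i)$, has a non-zero cuspidal component (\cite{MW}, Proposition I.3.4). This component generates a finite dimensional space under the Hecke operators of $M_J$. By Lemma \ref{gauss}(4), any joint eigenform in that space has the required Satake parameters. \epf

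By Franke's theorem \cite{Fr}, each $\varphi$ in (1) is in turn a sum of Laurent coefficients of Eisenstein series induced from cusp forms. So in the range $\re s>2\hv$, all Hecke-finite automorphic forms on the loop group are built from cusp forms on its finite dimensional Levi subgroups.

\section{Proof of Lemma \ref{classical}}

In this section we prove Lemma \ref{classical}, which was used in Theorem \ref{expansion}. Let $\mathcal V$ be the space in the lemma. We first show that it is finite dimensional.

For $J\subset(i)$, let $X_J$ be the symmetric space of the derived group of $M_J$. Then $U_J\bs G/K=\exp\fa_J\times X_J$. Choose an orthonormal basis of the cuspidal subspace of $L^2(M_J(\Z)\bs X_J)$ consisting of cusp forms $\phi$, with Laplace eigenvalues $-t_\phi\le0$. Only finitely many $t_\phi$ lie below any given bound. For $\varphi\in{\mathcal V}$ put
\[ F(H)=e^{-\rho(H)}\int_{M_J(\Z)\bs X_J}\varphi_J(e^Hx)\overline{\phi(x)}\,dx,\qquad H\in\fa_J. \]
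The integral converges, since $\phi$ is rapidly decreasing. A function of moderate growth is determined by its cuspidal components (\cite{MW}, Proposition I.3.4). So $\varphi$ is determined by the functions $F$, for all $J$ and $\phi$. The level condition and the equation $\Omega\varphi=\nu\varphi$ give, as distributions,
\begin{equation}\label{wave}
\partial_zF=kF,\qquad\Delta_JF=(\nu+t_\phi-(\rho_J,\rho_J))F.
\end{equation}
Here $\Delta_J$ is the second order operator attached to the invariant form on $\fa_J$.

The algebra $\cH_J/{\mathcal I}\cH_J$ is finite dimensional. So for each $\beta$ in a basis of $Y\cap\fa_J$, the function $F$ is killed by a fixed non-zero polynomial in the translation by $\beta\log p$. Hence $F$ is a finite sum of products of three factors: an exponential from a fixed finite set, a monomial of bounded degree, and a function that is periodic under $(Y\cap\fa_J)\log p$. Expanding the periodic functions in Fourier series, we get a unique expansion of distributions
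\[ F(H)=\sum_\mu F_\mu(H)e^{\mu(H)}. \]
The $F_\mu$ are polynomials of bounded degree. The forms $\mu$ run through a closed discrete set, which is independent of $\varphi$ and $\phi$ and on which $\re\mu$ is bounded. By uniqueness, each term satisfies (\ref{wave}).

Extend $\mu$ by zero on the orthogonal complement of $\fa_J$, and let $\mu'$ be its restriction to $Q^\vee\otimes\R$. If $F_\mu\ne0$, then $\mu(c)=k$ and
\[ (\mu',\mu')+2k\,\mu(d)=\nu+t_\phi-(\rho_J,\rho_J). \]
Since $\re k\ne0$, the imaginary part of this equation gives $|\im\mu(d)|\le C(1+|\im\mu'|)$. The real part then gives
\[ |\im\mu'|^2+t_\phi\le C(1+|\im\mu'|). \]
So $\mu$ and $t_\phi$ are bounded, and only finitely many triples $(J,\phi,\mu)$ can occur. This proves that $\mathcal V$ is finite dimensional.

On $\cF_{(i)}$, the operator $\Omega$ acts as a central element of the enveloping algebra of $M_{(i)}$. So $\mathcal V$ is stable under right convolution by compactly supported smooth functions on $M_{(i)}$ that are bi-invariant under $K\cap M_{(i)}$. These convolutions form a linear subspace of ${\rm End}\,{\mathcal V}$ whose closure contains the identity. Hence there is such a function $\alpha$ with $\varphi*\alpha=\varphi$ for all $\varphi\in{\mathcal V}$. Thus each $\varphi$ is smooth, and for $D$ in the center of the enveloping algebra we have $D\varphi=\varphi*D\alpha\in{\mathcal V}$. So $\varphi$ is finite under this center, and it is a classical automorphic form. \hfill $\Box$

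\end{document}
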